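\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\un}{\mathbf 1}

\begin{document}

\title{A random string with reflection in a $C^{1,\gamma}$ domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove strong existence and pathwise uniqueness for the vector-valued stochastic heat equation, driven by space-time white noise and reflected at the boundary of a bounded domain of $\R^d$. The boundary is only of class $C^{1,\gamma}$ and the direction of reflection is only $\gamma$-H\"older, where $\gamma>0$ and $d$ are arbitrary. No convexity is assumed. The solution is global if the reflection is normal or the domain is convex. For reflecting Brownian motion in dimension $d\ge3$, the corresponding theorem is known for $\gamma>1/2$, a threshold which is believed to be sharp. The proof is an induction on scales for the linearized equation, based on a Gaussian integration by parts and on the small size of the contact set.
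\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that a random string can be reflected in a domain with no convexity and no bound on its curvature. Let $O\subset\R^d$ be a bounded domain with $C^{1,\gamma}$ boundary and inner normal $n$, and let $g:\partial O\to\R^d$ be a $\gamma$-H\"older field with $g\cdot n>0$. We look for a pair $(u,\eta)$ such that
\begin{equation}\label{1}
\left\{\begin{array}{l}
\displaystyle\frac{\partial u}{\partial t}=\frac12\frac{\partial^2u}{\partial\theta^2}+g(u(t,\theta))\,\eta(t,\theta)+\dot W(t,\theta)\\[10pt]
u(0,\theta)=x(\theta),\quad u(t,0)=a,\quad u(t,1)=b\\[6pt]
u(t,\theta)\in\overline O,\quad \eta\ge0,\quad \eta(\{u\notin\partial O\})=0,
\end{array}\right.
\end{equation}
where $a,b\in O$ and $\dot W$ is an $\R^d$-valued space-time white noise. Inside $O$ this is the random string of Funaki \cite{fu}. At the boundary the measure $\eta$ pushes the string back in the direction $g$. Normal reflection is the case $g=n$.

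The scalar equation was solved by Nualart and Pardoux \cite{np}. Its invariant measure and its contact set were studied in \cite{za,dmz}, and it describes the fluctuations of an interface near a wall \cite{fo}. Bounebache \cite{bo} treated the vector-valued equation with normal reflection in a smooth convex domain, with an additional convex potential. Convexity is used there twice. It makes the invariant measure log-concave, which gives existence, and it makes the $L^2$ distance between two solutions decrease, which gives uniqueness. The results on systems in \cite{zh,sz}, and those on reflection in a subset of a Hilbert space in \cite{bdt,bz}, also concern convex sets and normal reflection.

For a diffusing particle much more is known. Normal reflection is well posed under an exterior ball condition \cite{ls,sa}, and oblique reflection is well posed for $C^2$ directions \cite{ls,di}. Below this regularity the noise has to be used. Pathwise uniqueness for reflecting Brownian motion in all $C^{1,\gamma}$ domains was stated in \cite{bh}, but the proof has a gap, see \cite[Remark 3.8]{bb}. It holds in the plane \cite{bbc}. For $d\ge3$, Bass and Burdzy \cite{bb} proved it for $\gamma>1/2$, and gave evidence that it fails for $\gamma<1/2$.

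We prove that for the string there is no such threshold. For every $\gamma>0$ and every $d$, equation \eqref{1} has a pathwise unique maximal solution. This solution is strong and is the limit of the penalized equations (Theorem \ref{main}). It is global for normal reflection in any $C^{1,\gamma}$ domain, and for any $g$ if the domain is convex (Theorem \ref{main2}). The initial string is assumed to be H\"older continuous with an exponent close to $1/2$, as Brownian paths are. The result is an instance of regularization by noise: if $\dot W$ is replaced by a bounded force, uniqueness can fail (Remark \ref{nonuniq}).

The main step is a bound on the derivative of the penalized flow which does not depend on the penalization. If the direction $g$ is frozen during a time $T$, the linearized equation reduces to a scalar equation with killing, and the maximum principle applies. We show by induction on $T$ that freezing produces a relative error of at most $T^{\gamma/8}$. We cut $[0,T]$ into $N$ steps of length $\tau$ and add up the errors of the steps. Their conditional means are small by an integration by parts, which requires no derivative of $g$. What remains is a martingale. Each of its increments lives near the few points where the string touches the boundary, on a set of length about $\sqrt\tau$, so that after $l$ further steps the heat kernel has reduced it by a factor $l^{-1/2}$. The squares of these factors add up to $\log N$, and therefore any positive $\gamma$ is enough. Heuristically, the same count for a particle gives $\sqrt N$ undamped increments, hence a loss $N^{1/4}$ against a gain of at most $N^{\gamma/2}$. This is the threshold of \cite{bb}.

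Several ingredients come from earlier work. The splitting into conditional means and a martingale is the idea of L\^e's stochastic sewing \cite{le}, here with a delayed conditioning as in \cite{ge}. It was applied to heat equations with irregular drift in \cite{ablm}. Those arguments need a drift of the form $f(u)$, which the reflection term is not; see the discussion in \cite{llz}. The integration by parts is that of Bismut, Elworthy and Li \cite{bi,el}; localized versions appear for instance in \cite{hm}. Estimating the contact set through the stationary scalar equation follows \cite{dmz}, and the stationary bound of Section \ref{global} follows \cite{bo}.

The plan is the following. Section \ref{setting} contains the definitions and the two theorems, and Section \ref{approx} the penalized equation. Sections \ref{conti} and \ref{contact} give pathwise H\"older bounds and estimates on the contact set. The integration by parts formula is in Section \ref{ibp}, and the induction on scales in Section \ref{linear}. Theorem \ref{main} is proved in Section \ref{strong} and Theorem \ref{main2} in Section \ref{global}.

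\section{Notations and setting}\label{setting}

We fix $d\ge1$, $\gamma\in\,]0,1]$ and a bounded connected open set $O\subset\R^d$ which is locally the region above the graph of a $C^{1,\gamma}$ function. The points $a,b$ and the field $g$ are as above. We denote by $W$ a cylindrical Wiener process in $L^2([0,1];\R^d)$ with respect to a filtration $(\cF_t)$ satisfying the usual conditions, and we write $u_t=u(t,\cdot)$.

\begin{definition}
A solution of \eqref{1} is a triple $(u,\eta,\zeta)$, where $\zeta\in\,]0,\infty]$ is a stopping time, $u$ is adapted, and a.s.
\begin{itemize}
\item $u:[0,\zeta[\,\times[0,1]\to\overline O$ is continuous, $u_0=x$, $u(t,0)=a$ and $u(t,1)=b$;
\item $\eta$ is a positive measure on $]0,\zeta[\,\times[0,1]$, carried by $\{u\in\partial O\}$ and finite on $]0,t]\times[0,1]$ for $t<\zeta$;
\item for all $h\in C_c^2(]0,1[;\R^d)$ and $t<\zeta$,
\begin{equation}\label{weak}
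\langle u_t-x,h\rangle=\frac12\int_0^t\langle u_s,h''\rangle\,ds+\int_{]0,t]\times[0,1]}h\cdot g(u)\,d\eta+\langle W_t,h\rangle.
\end{equation}
\end{itemize}
The solution is strong if $(\cF_t)$ can be taken to be the augmented filtration of $W$.
\end{definition}

Let $[x]_\alpha$ be the $\alpha$-H\"older seminorm of $x$, and let $\cX_\alpha$ be the set of paths $x:[0,1]\to\overline O$ from $a$ to $b$ with $[x]_\alpha<\infty$. Our main result is the following.

\begin{theorem}\label{main}
There is $\alpha=\alpha(\gamma)\in\,]0,1/2[$ such that the following holds for all $x\in\cX_\alpha$.
\begin{enumerate}
\item Equation \eqref{1} has a strong solution $(u,\eta,\zeta)$ such that $u_t\in\cX_\alpha$ for $t<\zeta$, and $[u_t]_\alpha\to\infty$ as $t\uparrow\zeta$ on $\{\zeta<\infty\}$.
\item If $(u',\eta',\zeta')$ is any solution with the same $x$ and $W$, then a.s. $\zeta'\le\zeta$ and $(u',\eta')=(u,\eta)$ before $\zeta'$.
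\item Let $u^\delta$ solve the penalized equation \eqref{appro}. For every $t$,
$\un_{\{t<\zeta\}}\sup_{s\le t}\|u^\delta_s-u_s\|_\infty\to0$ in probability as $\delta\to0$.
\end{enumerate}
\end{theorem}

The second result concerns the lifetime. Let $\mu$ be the law of the Brownian bridge from $a$ to $b$, and let $\nu$ be $\mu$ conditioned on staying in $\overline O$.

\begin{theorem}\label{main2}
Suppose that $g=n$, or that $O$ is convex. Then $\zeta=\infty$ a.s. for every $x\in\cX_\alpha$. If $g=n$, then $\nu$ is reversible, and the law of $u_t$ is absolutely continuous with respect to $\nu$ for all $x\in\cX_\alpha$ and $t>0$.
\end{theorem}

We do not know whether $\zeta$ can be finite for oblique reflection in a non-convex domain.

\begin{rem}\label{nonuniq}
Theorem \ref{main} has no deterministic counterpart. Let $\gamma<1$, and let $O\subset\R^2$ coincide near the origin with $\{y_2>0\}$, with $g(y)=(|y_1|^\gamma,1)$ there. Take a small smooth $\varphi\ge0$ which is positive at $0$ and $1$ and vanishes on an interval $J$. Put $x=(0,\varphi)$ and replace $\dot W$ by $(0,-\frac12\varphi''-\un_J)$. Then $u=(v,\varphi)$ and $\eta=\un_J\,dt\,d\theta$ solve \eqref{1} for a short time, as soon as $\partial_tv=\frac12v''+\un_J|v|^\gamma$ with zero data. One solution is $v=0$. Another is obtained by monotone iteration from the subsolution $c\,t^{1/(1-\gamma)}\phi_J$, where $\phi_J\geq0$ is the first Dirichlet eigenfunction of $J$ and $c$ is small.
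\end{rem}

\subsection{Notations}
We set
\[
\beta:=\gamma/100,\qquad \alpha:=1/2-\kappa,\qquad p:=1/\kappa,
\]
where $p$ is a large integer. We shall impose finitely many conditions of the form $j\kappa\le\gamma^2$, with $j$ a numerical constant. After $\kappa$, we choose a small time $T_0>0$. Constants $C,c>0$ may depend on $O,g,a,b,\gamma,\kappa$, but not on the parameters $\delta,M,T,\tau$ below. When a time scale $\tau$ has been specified,
\[
X\preceq Y\quad\text{means}\quad X\le C\tau^{-j\kappa}\,Y\quad\text{for a numerical constant }j.
\]
The norm of $L^p(\bbP)$ is $\|\cdot\|_p$, and $|Z|$ is the Lebesgue measure of $Z\subset[0,1]$. Initial conditions are allowed to be $\cF_0$-measurable, and estimates then hold conditionally on $\cF_0$.

\subsubsection*{The heat equation}
Let $G_t(\theta,\theta')$ be the Dirichlet kernel of $\partial_t-\frac12\partial_\theta^2$ on $[0,1]$. Let $P_t$ be the Markov semigroup of Brownian motion \emph{stopped} at $\{0,1\}$. It acts through $G_t$ on functions which vanish at $0$ and $1$. We use two standard facts.

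The first is the maximum principle. If a continuous function on a space-time rectangle is a distributional subsolution outside a closed set, then it attains its maximum on that set or on the parabolic boundary.

The second follows from optional stopping. Let $f$ be continuous, zero at time $0$ and at the endpoints $0,1$, and caloric in the strip $\{|\theta'-\theta|<R\}$. Then
\begin{equation}\label{exit}
|f(t,\theta)|\le2e^{-R^2/2t}\sup\{|f(s,\theta')|:s\le t,\ |\theta'-\theta|\le R\}.
\end{equation}

\subsubsection*{The noise}
We define
\[
w_{s,t}(\theta):=\int_s^t\!\!\int_0^1G_{t-r}(\theta,\theta')\,W(dr,d\theta'),\qquad
[w]_{s,t}:=\sup_{s\le r<r'\le t}\frac{\|w_{r,r'}\|_\infty}{(r'-r)^{\alpha/2}}.
\]
The variable $[w]_{s,t}$ depends only on the noise in $[s,t]$, and $[w]_{s,t}\le[w]_{s,r}+[w]_{r,t}$. We have $w_{s,t}=w_{0,t}-P_{t-s}w_{0,s}$, and $w_{0,\cdot}$ is H\"older of every order less than $1/2$ for the parabolic distance. Hence $[w]_{s,t}\to0$ as $t-s\to0$, locally uniformly, and by Fernique's theorem
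\begin{equation}\label{fernique}
\bbP([w]_{0,1}>M)\le Ce^{-cM^2}.
\end{equation}

\section{The approximating equation}\label{approx}

By a partition of unity there is $F\in C^{1,\gamma}(\R^d)$, constant outside a compact set, which is positive on $O$, negative outside $\overline O$, and has $\nabla F\ne0$ on $\partial O$. Multiplying $g$ by a positive continuous function changes only $\eta$. We may therefore suppose that $\nabla F\cdot g\ge2$ on $\partial O$. We extend $g$ to a bounded $\gamma$-H\"older field on $\R^d$. For normal reflection we take $g=c_0\nabla F$, with a large constant $c_0$.

Let $g_\delta$ be the mollification of $g$ at scale $\delta$. Let $F_\delta$ be the same mollification of $F$, plus a multiple of $\delta$ which ensures $F_\delta\ge F$. We put $F_0=F$ and $g_0=g$. The $C^{1,\gamma}$ norms of $F_\delta$ and the $C^\gamma$ norms of $g_\delta$ are bounded, and
\[
0\le F_\delta-F\le C\delta,\qquad|g_\delta-g|\le C\delta^\gamma,\qquad|Dg_\delta|\le C\delta^{\gamma-1}.
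\]
We fix small $r_0,\delta_0>0$ such that $F(a),F(b)>2r_0$ and, for $\delta,\delta'\in[0,\delta_0]$, we have $F_\delta-F\le r_0/2$ and
\begin{equation}\label{trans}
\nabla F_\delta(y')\cdot g_{\delta'}(y'')\ge1\quad\text{if }|F(y)|\le2r_0,\ |y'-y|\le r_0,\ |y''-y|\le r_0.
\end{equation}

Let $\psi$ be a smooth convex function with $\psi=0$ on $[0,\infty[$ and $\psi'=-1$ on $]-\infty,-1]$, so that $r^--1\le\psi(r)\le r^-$. For $0<\delta\le\delta_0$ we consider
\begin{equation}\label{appro}
\frac{\partial u}{\partial t}=\frac12\frac{\partial^2u}{\partial\theta^2}+g_\delta(u)\,\eta+\dot W,\qquad
\eta:=\delta^{-3}\,\psi\big(F_\delta(u)/\delta\big),
\end{equation}
with boundary values $a,b$. The drift is smooth and bounded, with bounded derivatives. Thus \eqref{appro} defines a flow $\Phi_{s,t}=\Phi^\delta_{s,t}$ of $C^1$ maps on continuous paths from $a$ to $b$, and $\Phi_{s,t}$ is independent of $\cF_s$. If $h$ is continuous and vanishes at $0$ and $1$, the derivative $z=D_hu$ with respect to the initial condition solves
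\begin{equation}\label{lin}
\frac{\partial z}{\partial t}=\frac12\frac{\partial^2z}{\partial\theta^2}+g_\delta(u)\,m+\eta\,Dg_\delta(u)z,\qquad m:=-\lambda\,\nabla F_\delta(u)\cdot z,
\end{equation}
with $z_0=h$ and zero boundary values. Here $\lambda:=-\delta^{-4}\psi'(F_\delta(u)/\delta)$ takes values in $[0,\delta^{-4}]$ and vanishes where $F_\delta(u)\ge0$.

By a \emph{$\delta$-solution} we mean a solution of \eqref{appro}, with $\zeta=\infty$, if $\delta>0$, and a solution of \eqref{1} if $\delta=0$. In both cases $\eta\ge0$ is supported by $\{F_\delta(u)\le0\}$. We set
\begin{align*}
K_{s,t}(\theta)&:=\int_{]s,t[\times[0,1]}G_{t-r}(\theta,\theta')\,\eta(dr,d\theta'),\\
V_{s,t}(\theta)&:=\int_{]s,t[\times[0,1]}G_{t-r}(\theta,\theta')\,g_\delta(u(r,\theta'))\,\eta(dr,d\theta').
\end{align*}

\begin{lemma}\label{mildlem}
For a $\delta$-solution and $s\le t<\zeta$,
\begin{equation}\label{mild}
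u_t=P_{t-s}u_s+w_{s,t}+V_{s,t}.
\end{equation}
The function $(t,\theta)\mapsto K_{s,t}(\theta)$ is finite and continuous, and it remains so if $\eta$ is multiplied by a bounded Borel function.
\end{lemma}

\begin{proof}
Only $\delta=0$ needs an argument. By \eqref{weak} and continuity, $\eta$ charges no line $\{t\}\times[0,1]$. On compact time intervals its support stays away from $\theta=0,1$. Let $U^f$ be the potential $K_{0,\cdot}$ of $f\eta$, extended by $0$ to negative times. By uniqueness for the heat equation, $U^{g(u)}$ is a.e. equal to the continuous function $u_t-P_tx-w_{0,t}$.

Each point of the support has a neighbourhood $Q$ and a vector $v$ such that $f_0:=v\cdot g(u)\un_Q\ge\un_Q$. The potential of a measure which vanishes on $Q$ is smooth in $Q$. So $U^{f_0}$ is a.e. equal on $Q$ to a continuous function. The equality holds everywhere on $Q$, because $U^{f_0}(t,\theta)$ is the increasing limit of $P_rU^{f_0}_{t-r}(\theta)$ as $r\downarrow0$. If $0\le f\le1$, then $U^{f\un_Q}$ and $U^{f_0-f\un_Q}$ are lower semicontinuous and their sum is continuous on $Q$. Hence both are continuous on $Q$, and the lemma follows.
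\end{proof}

\section{Continuity properties}\label{conti}

The results of this section are pathwise.

\begin{lemma}\label{holder}
Let $u$ be continuous on $[0,T]\times[0,1]$ with constant boundary values, and let $\rho\ge0$. If $[u_0]_\alpha\le A$ and $\|u_t-P_{t-s}u_s\|_\infty\le A((t-s)^{\alpha/2}+\rho)$ for all $s\le t$, then
\[
|u(t,\theta)-u(s,\theta')|\le CA\big(|t-s|^{\alpha/2}+|\theta-\theta'|^\alpha+\rho\big).
\]
\end{lemma}

\begin{proof}
Put $f_{s,t}=u_t-P_{t-s}u_s$ and $t_j=t-2^{-j}t$. Let $J$ be the first integer with $2^{-J}t\le|\theta-\theta'|^2$. Then
\[
u_t=P_tu_0+\sum_{j<J}P_{t-t_{j+1}}f_{t_j,t_{j+1}}+f_{t_J,t}.
\]
We have $[P_tu_0]_\alpha\le C[u_0]_\alpha$, and $\|(P_rf)'\|_\infty\le Cr^{-1/2}\|f\|_\infty$ if $f$ vanishes at $0$ and $1$. Summing two geometric series gives the bound for $s=t$. The general case follows from $u_t-u_s=(P_{t-s}u_s-u_s)+f_{s,t}$.
\end{proof}

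For $M\ge1$, let $\cA_\delta(M)$ be the set of paths $x:[0,1]\to\R^d$ from $a$ to $b$ with
\[
[x]_\alpha\le M,\qquad F_\delta(x)\ge-M\delta^{2\alpha}.
\]
Then $\cA_0(M)\subset\cA_\delta(M)$, and $\cX_\alpha$ is the union of the sets $\cA_0(M)$.

\begin{prop}\label{apriori}
There are $c_*,c_*'>0$ and $C_*\ge1$ with the following property. Let $u$ be a $\delta$-solution on $[0,t_1]$, where $t_1\le T\le1$, with $u_0\in\cA_\delta(M)$ and $[w]_{0,t_1}\le M$. Put
\[
\omega:=\sup\{|u(t,\theta)-u(t',\theta')|:t,t'\le t_1,\ |\theta-\theta'|\le\sqrt T\}.
\]
Assume one of the conditions
\begin{itemize}
\item[(a)] $\omega\le c_*$ and $F_\delta(u)\ge-r_0$;
\item[(b)] $M(T^{\alpha/2}+\delta^{2\alpha})\le c_*'$.
\end{itemize}
Then for $s\le t\le t_1$ we have $u_t\in\cA_\delta(C_*M)$ and
\begin{align}
\|u_t-u_s\|_\infty+\|K_{s,t}\|_\infty&\le C_*M(t-s)^{\alpha/2},\label{Kbound}\\
\|V_{s,t}-g_\delta(u_s)K_{s,t}\|_\infty&\le C\big(M(t-s)^{\alpha/2}\big)^{1+\gamma}.\label{comm}
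\end{align}
\end{prop}

\begin{proof}
Assume (a). Let $K^*_{s,t}=\sup_{r\in[s,t]}\|K_{s,r}\|_\infty$. By \eqref{exit}, the points with $|\theta'-\theta|\ge j\sqrt T$ contribute at most $2e^{-j^2/2}K^*_{s,t}$ to $K_{s,t}(\theta)$. Summing over $j$, we obtain
\begin{equation}\label{comm0}
\|V_{s,t}-g_\delta(u_r)K_{s,t}\|_\infty\le C\omega^\gamma K^*_{s,t},\qquad r\in[s,t].
\end{equation}
Take $\rho>0$, with $\rho\le\delta^{2\alpha}$ if $\delta>0$, and define the finite numbers
\[
B:=\sup_{s\le t\le t_1}\frac{\|K_{s,t}\|_\infty}{(t-s)^{\alpha/2}+\rho},\qquad D:=\delta^{-2\alpha}\sup F_\delta(u)^-,\qquad A:=M+B+D,
\]
with $D=0$ if $\delta=0$. Lemma \ref{holder} applies with the constant $CA$.

Let $(t,\theta)$ be a point where $F_\delta(u)\le0$. We expand $F_\delta(u_s)$ to first order around $u(t,\theta)$ and apply $P_{t-s}$. By \eqref{mild}, \eqref{comm0} and \eqref{trans},
\begin{equation}\label{key}
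F_\delta(u(t,\theta))\ge P_{t-s}F_\delta(u_s)(\theta)+K_{s,t}(\theta)-A'\big((t-s)^{\alpha/2}+\rho\big),
\end{equation}
where $A':=C(M+\omega^\gamma A)$. In particular
\[
K_{s,t}(\theta)\le D\delta^{2\alpha}+A'\big((t-s)^{\alpha/2}+\rho\big)
\]
on the support of $\eta$, hence everywhere by the maximum principle. If $t-s<\delta^4$, we use instead $\eta\le\delta^{-4}D\delta^{2\alpha}$, which gives $K_{s,t}\le D(t-s)^{\alpha/2}$. Thus $B\le D+A'$.

Suppose that $D>0$, and choose $(t,\theta)$ with $F_\delta(u(t,\theta))=-D\delta^{2\alpha}$. If $t\le\delta^4$, then \eqref{key} with $s=0$ gives $D\le M+2A'$. Otherwise let $s=t-\delta^4$. Then \eqref{key} gives $K_{s,t}(\theta)\le2A'\delta^{2\alpha}$. On the other hand, $\eta\ge\delta^{-4}(-F_\delta(u)-\delta)$. Using \eqref{key} between the times $r$ and $t$, we get
\[
K_{s,t}(\theta)\ge\delta^{-4}\int_s^t\big(-P_{t-r}F_\delta(u_r)(\theta)-\delta\big)\,dr\ge(D-2A'-1)\,\delta^{2\alpha}.
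\]
So $D\le4A'+1$. In all cases $A\le C(M+\omega^\gamma A)$, and $A\le CM$ if $c_*$ is small. Letting $\rho\to0$ gives $u_t\in\cA_\delta(C_*M)$ and \eqref{Kbound}. Then \eqref{comm} follows from \eqref{comm0}, applied on $[s,t]$ with $T=t-s$.

Under (b), with $c_*'$ small, the bounds just proved imply both inequalities of (a) strictly, for as long as (a) holds. By continuity (a) holds up to $t_1$.
\end{proof}

We shall mostly work under the assumption
\begin{equation}\tag{$R_T$}
T\le T_0,\qquad\delta^4\le T,\qquad u\text{ is a $\delta$-solution with }u_0\in\cA_\delta(T^{-\kappa}),
\end{equation}
and on the events
\[
\Omega_t:=\{[w]_{0,t}\le3T^{-\kappa},\ t<\zeta\},\qquad t\le T.
\]
On $\Omega_t$, Proposition \ref{apriori}(b) applies with $M=3T^{-\kappa}$. In particular, with $c_1:=(6C_*)^{-1/\kappa}$,
\begin{equation}\label{restart}
u_s\in\cA_\delta(\tau^{-\kappa})\text{ for }s\le t\quad\text{and}\quad[w]_{0,t}\le\tfrac12\tau^{-\kappa}\qquad\text{on }\Omega_t,\text{ if }\tau\le c_1T.
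\end{equation}
So the solution restarted at time $s$ satisfies $(R_\tau)$ when $\delta^4\le\tau\le c_1T$.

\section{The contact set}\label{contact}

The points of a path $x$ which may reach the boundary within a time $\tau$ are contained in
\[
Z_\tau(x):=\{\theta\in[0,1]:F(x(\theta))\le\tau^{1/4-3\kappa}\}.
\]
Indeed, under $(R_T)$ and on $\Omega_t$,
\begin{equation}\label{free}
\theta\notin Z_T(u_0)\ \Longrightarrow\ F(u(s,\theta'))>0\quad\text{for }s\le t,\ |\theta'-\theta|\le T^{1/2-\kappa},
\end{equation}
because $u$ oscillates by at most $CT^{1/4-2\kappa}$ on this rectangle. The next lemma shows that the noise makes these sets small.

\begin{lemma}\label{sparse}
Assume $(R_T)$, and let $\max(\delta^4,T^{1+2\beta})\le\tau\le t\le T$. For every $\theta$, and every interval $J$ of length $\sqrt t$, we have at scale $\tau$
\begin{align}
\bbP\big(\Omega_t,\ \theta\in Z_\tau(u_t)\big)&\preceq(\tau/t)^{3/4},\label{sp1}\\
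\big\|\un_{\Omega_t}\,|Z_\tau(u_t)\cap J|\,\big\|_p&\preceq\sqrt\tau.\label{sp2}
\end{align}
\end{lemma}

\begin{proof}
We use the following results of \cite{np,za}. On an interval $I$, the scalar equation
\[
\partial_tY=\tfrac12Y''+\xi+\eta^Y,\qquad Y\ge0,\quad\eta^Y\ge0,\quad\textstyle\int Y\,d\eta^Y=0,
\]
with zero boundary values and a white noise $\xi$, has a unique continuous solution. The law of the modulus of a three-dimensional Brownian bridge from $0$ to $0$ on $I$ is invariant.

Put $r=\tau^{1/4-3\kappa}$ and $\ell=\tau^\kappa\sqrt t$. Fix $\theta_0$, let $I=[\theta_0-\ell,\theta_0+\ell]$, and let $y_0=u_0(\theta_0)$. We work on $\Omega_t$. If $F(y_0)>r_0$, then $Z_\tau(u_t)$ does not meet $I$. Otherwise $I\subset\,]0,1[$, and $v:=\nabla F(y_0)$ satisfies $|v|\ge c$ by \eqref{trans}. On $[0,t]\times I$,
\[
|F(u)-F(y_0)-v\cdot(u-y_0)|\le CT^{(1/4-2\kappa)(1+\gamma)}\le r/2,
\]
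and $F(u)\ge-CT^{-\kappa}\delta^{2\alpha}\ge-r/2$. Hence
\[
y:=\big(F(y_0)+v\cdot(u-y_0)+r\big)/|v|
\]
is non-negative there. By \eqref{trans}, $\partial_ty\ge\frac12y''+\xi$, where $\xi=v\cdot\dot W/|v|$ is a scalar white noise.

Enlarge the probability space, and let $Y$ be the stationary scalar solution on $I$ driven by $\xi$, with $Y_0$ independent of $(u,\zeta,W)$. Let $P^I$ be the Dirichlet semigroup of $I$. The function $Y_s-y_s-P^I_sY_0$ is a subsolution where $Y>0$. It is non-positive where $Y=0$ and at time $0$. Therefore
\[
Y_t\le y_t+P^I_tY_0\le y_t+Ce^{-c\tau^{-2\kappa}}\|Y_0\|_\infty.
\]
On $\Omega_t\cap\{\|Y_0\|_\infty\le1\}$ we conclude that $Z_\tau(u_t)\cap I\subset\{Y_t\le Cr\}$. The event $\{\|Y_0\|_\infty\le1\}$ is independent of $(u,\zeta,W)$ and has probability at least $1/2$, so it can be removed at the cost of a factor $2$.

For $\theta_1<\dots<\theta_q$ in the middle half $I'$ of $I$, the Gaussian transition densities of the bridge give
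\[
\bbP\big(Y_t(\theta_i)\le Cr\text{ for all }i\big)\le C^q\Big(1\wedge\frac{r^3}{\ell^{3/2}}\Big)\prod_{i=2}^q\Big(1\wedge\frac{r^3}{(\theta_i-\theta_{i-1})^{3/2}}\Big).
\]
The case $q=1$ is \eqref{sp1}. Integrating the case $q=p$ gives $\E|\{Y_t\le Cr\}\cap I'|^p\le Cr^{2p}$. Since $J$ is covered by $C\tau^{-\kappa}$ intervals $I'$, \eqref{sp2} follows.
\end{proof}

By iteration, \eqref{sp1} extends to all smaller scales.

\begin{lemma}\label{sparse2}
Assume $(R_T)$, and let $\delta^4\le\tau\le t\le T$ with $\tau>0$. Then
\[
\E\big[\un_{\Omega_t}|Z_\tau(u_t)|\big]\le C\,\tau^{3/4-\beta}\,t^{-4/5}.
\]
\end{lemma}

\begin{proof}
We may suppose $\tau\le c_1t$. Define $\tau_0=\tau$ and $\tau_{j+1}=\tau_j^{1/(1+\beta)}$, and let $J$ be the last index with $\tau_J\le c_1t$. Then $\tau_J\ge(c_1t)^{1+\beta}$. Put $s_j=t+\tau-\tau_j$. On $\Omega_t$, if $\theta\in Z_\tau(u_t)$, then \eqref{Kbound} shows that $\theta\in Z_{\tau_j}(u_{s_j})$ for all $j\le J$.

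By \eqref{restart} we can apply \eqref{sp1} on $[s_{j+1},s_j]$, conditionally on $\cF_{s_{j+1}}$, with $(T,\tau)$ replaced by $(\tau_{j+1},\tau_j)$. We absorb the constant into $\tau_j^{-\kappa}$. For a numerical constant $j_0$ this gives
\[
\bbP\big(\Omega_t,\ \theta\in Z_\tau(u_t)\big)\le\prod_{j<J}\tau_j^{-j_0\kappa}\Big(\frac{\tau_j}{\tau_{j+1}}\Big)^{3/4}\le\tau^{-2j_0\kappa/\beta}\Big(\frac\tau{\tau_J}\Big)^{3/4}.
\]
It remains to take $2j_0\kappa\le\beta^2$ and to integrate over $\theta$.
\end{proof}

\section{An integration by parts formula}\label{ibp}

The following formula bounds the mean of a derivative by the size of the function. We fix a smooth $\chi:\R_+\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty[$.

\begin{lemma}\label{bismut}
Let $\delta>0$, $0<\tau\le t\le1$ and $M\ge1$. Let $A$ be a bounded $C^1$ function, with bounded derivative, of $(u_s)_{s\in[\tau,t]}\in C([\tau,t]\times[0,1])$. If $|A|\le L$ on $\{[w]_{0,t}\le2M\}$, then
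\[
\Big|\E\Big[\chi\Big(\frac{[w]_{0,t}}M\Big)D_hA\Big]\Big|\le\frac{CL}{\sqrt\tau}\,\sup_{s\le\tau}\Big(\E\big[\un_{\{[w]_{0,s}\le2M\}}\|z_s\|_{L^2}^2\big]\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $X=\chi([w]_{0,t}/M)$, and let $\cD$ be the Malliavin derivative. We have
\[
\Big\|\int_r^{r'}P_{r'-s}v_s\,ds\Big\|_\infty\le C(r'-r)^{1/4}\|v\|_{L^2([0,1]^2)}
\]
for $v$ vanishing at $\theta=0,1$. So $[w]_{0,t}$ is Lipschitz along the Cameron--Martin space. It follows (see \cite[Chapter 5]{bog}) that $X$ is Malliavin differentiable, with $\|\cD X\|\le C\un_{\{[w]_{0,t}\le2M\}}$.

Consider the adapted process $v_s:=\tau^{-1}z_s\un_{\{s\le\tau,\,[w]_{0,s}\le2M\}}$. The derivative $\cD_vu$ solves the linear equation \eqref{lin} with source $v$ and zero initial condition. On $\{X\neq0\}$ it is therefore equal to $(1\wedge\frac s\tau)z_s$, and $\cD_vA=D_hA$. Gaussian integration by parts gives
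\[
\E[X\,D_hA]=\E\Big[A\Big(X\int_0^\tau\langle v_s,dW_s\rangle-\cD_vX\Big)\Big].
\]
We conclude by the Cauchy--Schwarz inequality and It\^o's isometry.
\end{proof}

\section{The linearized equation}\label{linear}

In this section $\delta>0$, and $z=D_hu$ solves \eqref{lin}. We define
\begin{align*}
k_{s,t}&:=D_hK_{s,t}=\int_s^tP_{t-r}m_r\,dr,\\
e_{s,t}&:=D_hV_{s,t}-g_\delta(u_s)\,k_{s,t}=z_t-P_{t-s}z_s-g_\delta(u_s)\,k_{s,t}.
\end{align*}
Thus $e_{s,t}$ is the error made by freezing the direction of reflection at time $s$.

We measure it with weights. A function $S:[0,1]\to\,]0,\infty[$ is a \emph{$T$-weight} if $\log S$ is $T^{-1/2}$-Lipschitz. Then $cS\le P_tS\le CS$ for $t\le T$, and $S$ is also a $\tau$-weight for $\tau\le T$. We write $|f|_S:=\sup|f|/S$. The following estimate is the core of the paper.

\begin{prop}\label{core}
Assume $(R_T)$ with $\delta>0$. For every $T$-weight $S$ and every $h$,
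\begin{equation}\label{coreeq}
\Big\|\un_{\{[w]_{0,T}\le T^{-\kappa}\}}\sup_{t\le T}|e_{0,t}|_S\Big\|_p\le T^{\gamma/8}\,|h|_S.
\end{equation}
\end{prop}

The event $\{[w]_{t,T}\le T^{-\kappa}/2\}$ is independent of $\cF_t$ and has probability at least $1/2$. Hence \eqref{coreeq}, for a given $T$, implies for all $t\le T$
\begin{equation}\label{corestop}
\Big\|\un_{\{[w]_{0,t}\le T^{-\kappa}/2\}}\sup_{s\le t}|e_{0,s}|_S\Big\|_p\le2T^{\gamma/8}\,|h|_S.
\end{equation}

\subsection{The frozen equation}
We first show that $e$ controls $z$, and that $e$ is negligible away from the contact set.

\begin{lemma}\label{frozen}
Assume $(R_T)$, let $S$ be a $T$-weight, and put $e^*=\sup_{s\le t}|e_{0,s}|_S$. On $\Omega_t$,
\begin{align}
|k_{0,s}|+|z_s|&\le C\big(P_s|h|+e^*S\big),&&s\le t,\label{fr1}\\
|e_{0,t}(\theta)|&\le T^2\big(|h|_S+e^*\big)S(\theta),&&\theta\notin Z_T(u_0).\label{fr2}
\end{align}
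\end{lemma}

\begin{proof}
The scalar function $k_s=k_{0,s}$ vanishes on the parabolic boundary and solves
\[
\partial_sk=\tfrac12k''-\lambda\big(\nabla F_\delta(u_s)\cdot g_\delta(u_0)\,k+\nabla F_\delta(u_s)\cdot(P_sh+e_{0,s})\big).
\]
Where $\lambda>0$ we have $\nabla F_\delta(u_s)\cdot g_\delta(u_0)\ge1$, by \eqref{trans}. The second term in the bracket is bounded in absolute value by the caloric function $H_s:=C(P_s|h|+e^*P_sS)$. So $\pm k-H$ is a subsolution where it is positive, and $|k|\le H$. This proves \eqref{fr1}.

If $\theta\notin Z_T(u_0)$, then by \eqref{free} both $k$ and $z_s-P_sh$ are caloric within distance $T^{1/2-\kappa}$ of $\theta$. On that strip $S\le e^{T^{-\kappa}}S(\theta)$, while \eqref{exit} provides a factor $2e^{-T^{-2\kappa}/2}$. Thus \eqref{fr2} follows from \eqref{fr1}.
\end{proof}

\subsection{Proof of Proposition \ref{core}}
We fix $\delta$ and normalize $|h|_S=1$. Since the coefficients of \eqref{lin} are bounded, all the norms below are finite.

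\subsubsection*{The smallest scales}
Suppose that $T^{1+\gamma/16}\le\delta^4\le T$. By \eqref{lin}, $e_{0,t}(\theta)$ is the integral against $G_{t-r}(\theta,\theta')\,dr\,d\theta'$ of
\[
\big(g_\delta(u(r,\theta'))-g_\delta(u_0(\theta))\big)m(r,\theta')+\big(\eta\,Dg_\delta(u)z\big)(r,\theta').
\]
On $\Omega_T$ we have $|m|\le C\delta^{-4}|z|$ and $\eta\,|Dg_\delta(u)|\le CT^{-\kappa}\delta^{-4}\delta^{2\alpha+\gamma-1}$. With Proposition \ref{apriori}, at scale $T$,
\[
\sup_t|e_{0,t}|_S\preceq T\delta^{-4}\,T^{\gamma/4}\sup_t|z_t|_S\le T^{3\gamma/16}\sup_t|z_t|_S.
\]
Together with \eqref{fr1}, this gives $\sup_t|e_{0,t}|_S\le T^{\gamma/8}$.

\subsubsection*{The induction}
Now let $\delta^4<T^{1+\gamma/16}$. Put
\[
N:=\lceil T^{-\beta}\rceil,\qquad\tau:=T/N,\qquad t_i:=i\tau.
\]
Then $\delta^4\le T^{1+2\beta}\le\tau\le T^{1+\beta}\le c_1T$. Finitely many such reductions of $T$ lead to the range already treated. So we may assume the proposition at scale $\tau$, and we have to prove it at scale $T$. The symbol $\preceq$ refers to $\tau$. We write $e_i=e_{t_i,t_{i+1}}$, $k_i=k_{t_i,t_{i+1}}$ and
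\[
\bar z_i:=\un_{\Omega_{t_i}}|z_{t_i}|_S,\qquad\bar e_i:=\un_{\Omega_{t_{i+1}}}\sup_{t\in[t_i,t_{i+1}]}|e_{t_i,t}|_S.
\]
By \eqref{restart}, the Markov property and the induction hypothesis,
\begin{equation}\label{hyp}
\E\big[\bar e_i^{\,p}\mid\cF_{t_i}\big]^{1/p}\le\tau^{\gamma/8}\,\bar z_i.
\end{equation}

\subsubsection*{Step 1: a first bound}
For $t\in[t_j,t_{j+1}]$ we decompose $z_t-P_th$ and $k_{0,t}$ along the grid. This gives
\begin{equation}\label{dec}
e_{0,t}=\sum_{i<j}P_{t-t_{i+1}}e_i+e_{t_j,t}+R_t,
\end{equation}
where
\begin{align*}
R_t={}&\sum_{i<j}\Big(P_{t-t_{i+1}}\big(g_\delta(u_{t_i})k_i\big)-g_\delta(u_0)P_{t-t_{i+1}}k_i\Big)\\
&+\big(g_\delta(u_{t_j})-g_\delta(u_0)\big)k_{t_j,t}.
\end{align*}
We use the H\"older bound on $u$, and \eqref{fr1} on each step. On $\Omega_{t_{j+1}}$ we find
\begin{equation}\label{rest}
|R_t|_S\preceq T^{\gamma/4}\sum_{i\le j}(\bar z_i+\bar e_i).
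\end{equation}
Let $\Lambda=\max_i\|\bar z_i\|_p$, and note that $T^{\gamma/4}\le\tau^{\gamma/8}$. By \eqref{fr1} at scale $T$ and \eqref{hyp}--\eqref{rest}, we have $\bar z_i\le C+Y_i$, with $Y_i\ge0$ and $\|Y_i\|_p\preceq N\tau^{\gamma/8}\Lambda$. Since $3\beta/2<\gamma/8$, this implies $\|Y_i\|_p\le N^{-1/2}\Lambda$. Hence
\begin{equation}\label{first}
\Lambda\le C,\qquad\|\bar e_i\|_p\le C\tau^{\gamma/8},\qquad\bar z_i\le C+Y_i,\quad\|Y_i\|_p\le CN^{-1/2}.
\end{equation}
So far we have lost a factor $N$ in the sum in \eqref{dec}. The next steps remove it. For $1\le i<N$ let
\[
\chi_i:=\chi\big(T^\kappa[w]_{t_{i-1},t_{i+1}}\big),\qquad\tilde e_i:=\un_{\{[w]_{0,t_{i-1}}\le T^{-\kappa}\}}\,\chi_i\,e_i.
\]
This function is $\cF_{t_{i+1}}$-measurable. It vanishes outside $\Omega_{t_{i+1}}$, and it equals $e_i$ on the event in \eqref{coreeq}.

\subsubsection*{Step 2: the conditional means}
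We claim that for every $\theta$
\begin{equation}\label{mean}
\big|\E[\tilde e_i(\theta)\mid\cF_{t_{i-1}}]\big|\preceq\tau^{\gamma/4}\,S(\theta)\,\bar z_{i-1}.
\end{equation}
We condition on $\cF_{t_{i-1}}$, on the event $\{[w]_{0,t_{i-1}}\le T^{-\kappa}\}$, and shift $t_{i-1}$ to $0$. By linearity we have to bound $\E[\chi_1e_1(\theta)]$ for an initial direction $h'$ with $|h'|\le S$. For any direction $f$ and any $\tau$-weight $S'$, two applications of \eqref{corestop} and \eqref{fr1} at scale $\tau$ give
\begin{equation}\label{two}
\sup_{s\le\tau}\big\|\un_{\{[w]_{0,s}\le2T^{-\kappa}\}}|z_s|_{S'}\big\|_p+\big\|\chi_1\big(|e_1|_{S'}+|k_1|_{S'}\big)\big\|_p\le C|f|_{S'}.
\end{equation}

Let $\ell=\tau^{1/2-\kappa}$, so that $\ell\le\sqrt T$. With a continuous cutoff we write $h'=f^{\rm near}+f^{\rm far}$. Both parts are bounded by $S$. The first vanishes at distance more than $2\ell$ from $\theta$, and the second at distance less than $\ell$.

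Since $T^{-1/2}\le\frac12\tau^{-1/2}$, the function $f^{\rm far}$ is bounded by the $\tau$-weight
\[
\theta'\mapsto e^{-\tau^{-\kappa}/2}\,S(\theta)\,e^{|\theta'-\theta|/\sqrt\tau}.
\]
By \eqref{two}, its contribution is at most $Ce^{-\tau^{-\kappa}/2}S(\theta)$.

The function $f^{\rm near}$ is bounded by $CS'$, where $S'$ is the $\tau$-weight
\[
S'(\theta'):=S(\theta)\,e^{-(|\theta'-\theta|-2\ell)^+/\sqrt\tau},\qquad\|S'\|_{L^2}\preceq\tau^{1/4}S(\theta).
\]
Let $v=g_\delta(u_0(\theta))$, which we regard as a constant vector, and let
\[
A:=V_{\tau,2\tau}(\theta)-v\,K_{\tau,2\tau}(\theta).
\]
This is a smooth bounded function of $(u_s)_{s\in[\tau,2\tau]}$. By \eqref{Kbound} and \eqref{comm}, $|A|\preceq\tau^{(1+\gamma)/4}$ on $\{[w]_{0,2\tau}\le2T^{-\kappa}\}$. Lemma \ref{bismut} and \eqref{two} give
\[
\big|\E[\chi_1D_{f^{\rm near}}A]\big|\preceq\tau^{(1+\gamma)/4}\,\tau^{-1/2}\,\tau^{1/4}S(\theta)=\tau^{\gamma/4}S(\theta).
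\]
Finally, for this direction,
\[
D_{f^{\rm near}}A-e_1(\theta)=\big(g_\delta(u_\tau(\theta))-v\big)k_1(\theta).
\]
By \eqref{Kbound} and \eqref{two}, this difference also contributes $\preceq\tau^{\gamma/4}S(\theta)$. This proves \eqref{mean}.

\subsubsection*{Step 3: damping by the heat kernel}
We claim that for $0\le l\le N$ and every $\theta$
\begin{equation}\label{damp}
\|P_{l\tau}\tilde e_i(\theta)\|_p\preceq\tau^{\gamma/8}\,S(\theta)\,\big((l+1)^{-1/2}+i^{-1/2}\big).
\end{equation}
Let $Z_i=Z_\tau(u_{t_i})$. By \eqref{fr2} at scale $\tau$,
\[
|\tilde e_i|\le\bar e_i\,S\un_{Z_i}+\tau^2(\bar z_i+\bar e_i)\,S.
\]
The second term is negligible by \eqref{first}. For the first, put
\[
Q:=\un_{\Omega_{t_i}}P_{l\tau}(S\un_{Z_i})(\theta)/S(\theta).
\]
This variable is $\cF_{t_i}$-measurable and bounded by $C$. The set $Z_i$ does not contain $0$ or $1$, so for $l\ge1$
\[
Q\le C\,\un_{\Omega_{t_i}}(l\tau)^{-1/2}\int_{Z_i}e^{-|\theta'-\theta|/\sqrt{l\tau}}\,d\theta'.
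\]
An interval of length $\sqrt{l\tau}$ is covered by at most $1+\sqrt{l/i}$ intervals of length $\sqrt{t_i}$. Hence \eqref{sp2} gives $\|Q\|_p\preceq(l+1)^{-1/2}+i^{-1/2}$, a bound which is trivial for $l=0$. By \eqref{hyp} and \eqref{first},
\[
\|\bar e_iQ\|_p\le\tau^{\gamma/8}\|\bar z_iQ\|_p\le C\tau^{\gamma/8}\big(\|Q\|_p+N^{-1/2}\big),
\]
and \eqref{damp} follows.

\subsubsection*{Step 4: conclusion}
For $j\le N$ let
\[
X_j:=\sum_{i=1}^{j-2}P_{(j-2-i)\tau}\,\tilde e_i.
\]
The variables $\tilde e_i-\E[\tilde e_i\mid\cF_{t_{i-1}}]$ form two sequences of martingale differences, one for even $i$ and one for odd $i$. By the inequalities of Burkholder and Minkowski, and by \eqref{first}, \eqref{mean} and \eqref{damp},
\[
\|X_j(\theta)\|_p\preceq S(\theta)\big(\tau^{\gamma/8}\sqrt{\log N}+N\tau^{\gamma/4}\big).
\]
H\"older's inequality gives $|P_\tau X_j|_S\le C\tau^{-1/2p}\|X_j/S\|_{L^p(0,1)}$. A maximum over $N$ indices costs a factor $N^{1/p}$. Since $1/p=\kappa$, we obtain
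\[
\Big\|\max_j|P_\tau X_j|_S\Big\|_p+\Big\|\max_i\bar e_i\Big\|_p\preceq\tau^{\gamma/8}+N\tau^{\gamma/4}.
\]
On the event in \eqref{coreeq}, the sum in \eqref{dec} equals $P_{t-t_j}P_\tau X_j$ plus the terms $i=0$ and $i=j-1$. These two terms and $e_{t_j,t}$ are bounded by $CS\max_i\bar e_i$. With \eqref{rest}, the left side of \eqref{coreeq} is therefore
\[
\preceq\tau^{\gamma/8}+NT^{\gamma/4}\le3\,T^{(1+\beta)\gamma/8}.
\]
That is, it is at most $CT^{\beta\gamma/8-j_0\kappa}\,T^{\gamma/8}$ for a numerical constant $j_0$. Neither $C$ nor $j_0$ depends on the stage of the induction. We take $j_0\kappa\le\beta\gamma/16$, and then $T_0$ small. This gives \eqref{coreeq}. \qed

\section{Pathwise uniqueness and strong solutions}\label{strong}

\subsection{Stability of the approximating flow}
We first deduce from Proposition \ref{core} that the flow is almost Lipschitz in $L^1$. The function $\theta\mapsto\sup_{\theta'}|h(\theta')|e^{-|\theta-\theta'|/\sqrt\tau}$ is the smallest $\tau$-weight above $|h|$, if $h\neq0$. We denote its integral by $\|h\|_{(\tau)}$. This is a norm, and it dominates $\|h\|_{L^1}$.

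\begin{lemma}\label{L1}
Assume $(R_T)$, and let $0<\delta^4\le\tau\le c_1T$ and $t\le T$. Then
\[
\E\big[\un_{\Omega_t}\|z_t\|_{L^1}\big]\le C\tau^{-\beta}\|h\|_{(\tau)}.
\]
\end{lemma}

\begin{proof}
Consider first a solution satisfying $(R_\sigma)$, and a scale $\sigma'\in[\sigma^{1+\beta},\sigma]$. Let $S$ and $S'$ be the smallest $\sigma$-weight and $\sigma'$-weight above $|h|$. A $\sigma'$-weight is comparable to its averages over intervals of length $\sqrt{\sigma'}$. Hence
\[
S(\theta)\le\frac C{\sqrt{\sigma'}}\int_0^1e^{-|\theta-\theta'|/\sqrt\sigma}S'(\theta')\,d\theta',\qquad\int_0^1S\le C\sigma^{-\beta/2}\|h\|_{(\sigma')}.
\]
We also have $\|P_s|h|\|_{L^1}\le\|h\|_{L^1}$ and $\|P_\sigma|h|\|_{(\sigma)}\le C\|h\|_{L^1}$. Since $\beta/2<\gamma/8$, \eqref{fr1} and \eqref{corestop} give for $s\le\sigma$
\[
\E\big[\un_{\{[w]_{0,s}\le\sigma^{-\kappa}/2\}}\|z_s\|_{L^1}\big]\le C\|h\|_{(\sigma')}.
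\]
For $s=\sigma$ the same bound holds with $\|z_\sigma\|_{(\sigma)}$ in place of $\|z_\sigma\|_{L^1}$.

By \eqref{restart}, we can apply this on consecutive intervals of lengths $\tau_1,\tau_2,\dots$, where $\tau_0=\tau$ and $\tau_{j+1}=\min(\tau_j^{1/(1+\beta)},c_1T)$. Time $t$ is reached after at most $C\log\log(1/\tau)$ steps, and each step costs a factor $C$.
\end{proof}

For $M\ge1$ we set $T(M):=\min(T_0,(C_1M)^{-1/\kappa})$, where $C_1$ is a large constant, fixed by the next two proofs.

\begin{lemma}\label{lip}
Let $T=T(M)$ and $0<\delta^4\le T$. Let $x,x'\in\cA_\delta(M)$ with $\|x-x'\|_\infty\le c$. Then
\begin{equation}\label{lip1}
\Big\|\un_{\{[w]_{0,T}\le M\}}\sup_{t\le T}\|\Phi_{0,t}x-\Phi_{0,t}x'\|_\infty\Big\|_p\le C\|x-x'\|_\infty.
\end{equation}
Moreover, for every smooth cylindrical function $f$ with $|f|\le1$ and bounded derivative,
\begin{equation}\label{lip2}
\Big|\E\Big[\chi\Big(\frac{[w]_{0,T}}M\Big)\big(f(\Phi_{0,T}x)-f(\Phi_{0,T}x')\big)\Big]\Big|\le\frac C{\sqrt T}\|x-x'\|_\infty.
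\end{equation}
\end{lemma}

\begin{proof}
We join $x$ to $x'$ by a segment bent towards the interior:
\[
x^r:=x+r(x'-x)+r(1-r)|x'-x|\,g_{\delta_0}(x),\qquad r\in[0,1].
\]
Where $F(x)>2r_0$ we have $F_\delta(x^r)>0$. Elsewhere, by \eqref{trans},
\[
F_\delta(x^r)\ge(1-r)F_\delta(x)+rF_\delta(x')+r(1-r)\big(|x'-x|-C|x'-x|^{1+\gamma}\big).
\]
So $x^r\in\cA_\delta(C_1M)\subset\cA_\delta(T^{-\kappa})$, and $|\partial_rx^r|\le C|x'-x|$. We integrate over $r$ the bounds \eqref{fr1} and \eqref{corestop}, with $S=1$. This gives \eqref{lip1}, and with Lemma \ref{bismut} it gives \eqref{lip2}.
\end{proof}

\subsection{Comparison with an arbitrary solution}
The next estimate gives existence and uniqueness at the same time.

\begin{prop}\label{compare}
Let $x\in\cA_0(M)$, $t\le T=T(M)$, $0<\delta^2\le c_1T$ and $0\le\delta'\le\delta$. Every $\delta'$-solution $v$ starting from $x$, with lifetime $\zeta$, satisfies
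\[
\E\big[\un_{\{[w]_{0,t}\le M,\ t<\zeta\}}\|v_t-\Phi^\delta_{0,t}x\|_{L^1}\big]\le C\delta^{2\gamma/5}.
\]
\end{prop}

\begin{proof}
Define the scale $\tau$ by $\tau^{(1+\gamma)/4}=\delta$, so that $\delta^4\le\tau\le\delta^2$. Let $t_i=\min(i\tau,t)$ and $u^i_s=\Phi_{t_i,s}v_{t_i}$. Then
\begin{equation}\label{tele}
v_t-\Phi_{0,t}x=\sum_{i:\,t_i<t}\big(\Phi_{t_{i+1},t}\,v_{t_{i+1}}-\Phi_{t_{i+1},t}\,u^i_{t_{i+1}}\big).
\end{equation}
We estimate $h_i:=v_{t_{i+1}}-u^i_{t_{i+1}}$ on the event $\{[w]_{0,t_{i+1}}\le M,\ t_{i+1}<\zeta\}$, which belongs to $\cF_{t_{i+1}}$. There Proposition \ref{apriori} applies to $v$ and to $u^i$, and both take values in $\cA_\delta(CM)$.

Write $y=v_{t_i}$, and let $K$ and $K'$ be the potentials $K_{t_i,\cdot}$ of $u^i$ and of $v$. By \eqref{mild}, \eqref{Kbound} and \eqref{comm}, we have on $[t_i,t_{i+1}]$
\begin{align*}
|u^i-v-g(y)(K-K')|&\preceq\delta,\\
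|F(u^i)-F(v)-\nabla F(y)\cdot g(y)\,(K-K')|&\preceq\delta.
\end{align*}
On the support of the measure $\eta$ of $u^i$, we have $F(u^i)\le0$, $F(v)^-\preceq\delta$ and $\nabla F(y)\cdot g(y)\ge1$. So $K-K'\preceq\delta$ there. Outside this support $K-K'$ is a subsolution, so the bound holds everywhere. The same argument applies to $K'-K$. We conclude that $|u^i-v|\preceq\delta$ on $[t_i,t_{i+1}]\times[0,1]$.

If $\theta\notin Z_\tau(y)$, then by \eqref{free} the difference $u^i-v$ is caloric within distance $\tau^{1/2-\kappa}$ of $\theta$. We apply \eqref{exit} at the points $\theta'$ within half of this distance, and use the exponential factor at the other points. This gives $\sup_{\theta'}|h_i(\theta')|e^{-|\theta-\theta'|/\sqrt\tau}\le\tau^2$. Therefore
\[
\|h_i\|_{(\tau)}\preceq\delta\,|Z_\tau(v_{t_i})|+\tau^2.
\]

On the segment between $u^i_{t_{i+1}}$ and $v_{t_{i+1}}$, the function $F_\delta$ differs from its linear interpolation by at most $C\|h_i\|_\infty^{1+\gamma}\le\delta$. Hence the segment lies in $\cA_\delta(C_1M)$. We apply Lemma \ref{L1} along it, conditionally on $\cF_{t_{i+1}}$, and then Lemma \ref{sparse2}. By \eqref{tele}, the expectation in the statement is
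\[
\preceq\tau^{-\beta}\Big(\delta+\delta\sum_{1\le i\le T/\tau}\tau^{3/4-\beta}(i\tau)^{-4/5}+\tau\Big)\le C\tau^{\gamma/4-2\beta}.
\]
It is therefore at most $C\tau^{\gamma/5}\le C\delta^{2\gamma/5}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\subsubsection*{Local solutions}
Let $x\in\cA_0(M)$, $u^\delta_t=\Phi^\delta_{0,t}x$ and
\[
\sigma:=T(M)\wedge\inf\{t:[w]_{0,t}\ge M\}>0.
\]
By Proposition \ref{apriori}, the functions $u^\delta$ are uniformly H\"older on $[0,\sigma]\times[0,1]$. By Proposition \ref{compare} with $\delta'>0$, they are Cauchy in $L^1$. So they converge uniformly, in probability, to a function $u$ which is adapted to the filtration of $W$ and satisfies $F(u)\ge0$.

The supports of the measures $\eta^\delta$ stay at a fixed distance from $\theta=0,1$. Integrating $K_{0,\sigma}$ against $\sin\pi\theta$ shows that their masses are bounded. Along a sequence for which $u^\delta\to u$ a.s., every weak limit point $\eta$ is carried by $\{F(u)=0\}$ and satisfies \eqref{weak}. This identity determines $g(u)\eta$, hence $\eta$, in terms of $u$ and $W$. We have found a strong solution on $[0,\sigma]$.

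By Proposition \ref{compare} with $\delta'=0$, any solution $(u',\eta',\zeta')$ is also the limit of $u^\delta$ on $[0,\sigma\wedge\zeta'[$. So it coincides there with $(u,\eta)$.

\subsubsection*{The maximal solution}
We restart at $\sigma_1=\sigma$ with $M$ replaced by $\lceil1+[u_{\sigma_1}]_\alpha\rceil$, and so on. This gives stopping times $\sigma_j\uparrow\zeta$ and a strong solution on $[0,\zeta[$. Any other solution agrees with it before $\zeta\wedge\zeta'$.

On $\{\zeta<\infty\}$ the numbers $[u_{\sigma_j}]_\alpha$ are unbounded, since otherwise the increments $\sigma_{j+1}-\sigma_j$ would be bounded below. If $[u_t]_\alpha$ were bounded along some sequence $t\uparrow\zeta$, Proposition \ref{apriori}(b) would bound it on a left neighbourhood of $\zeta$. Hence $[u_t]_\alpha\to\infty$. If $\zeta<\zeta'$, then $u$ would be uniformly continuous on $[0,\zeta[\,\times[0,1]$, and finitely many applications of Proposition \ref{apriori}(a) would bound $[u_t]_\alpha$. So $\zeta'\le\zeta$. This proves (1) and (2).

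\subsubsection*{Convergence}
Fix $t$ and $M$. Let $E$ be the event that $t<\zeta$, that $[w]_{0,t+1}\le M$, and that $u$ is $\alpha$-H\"older on $[0,t]\times[0,1]$ for the parabolic distance, with constant $M$. These events increase to $\{t<\zeta\}$ as $M\to\infty$.

On $E$, as long as $\|u^\delta_s-u_s\|_\infty$ stays below a small constant, Proposition \ref{apriori}(a) applies to $u^\delta$ on consecutive intervals whose length depends only on $M$. It gives $u^\delta_s\in\cA_\delta(L)$ for some $L=L(M,t)\ge M$.

Cut $[0,t]$ into intervals of length at most $T(L)$. Suppose that $u^\delta\to u$ in probability on $E$, up to the left endpoint $s$ of one of them. On that interval, $\Phi^\delta_{s,\cdot}u^\delta_s-\Phi^\delta_{s,\cdot}u_s\to0$ by \eqref{lip1}, and $\Phi^\delta_{s,\cdot}u_s\to u$ by Propositions \ref{compare} and \ref{apriori}. So (3) follows by induction. \qed

\section{Global solutions}\label{global}

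We now prove Theorem \ref{main2}.

\subsection{Normal reflection}
Here $g_\delta=c_0\nabla F_\delta$, so the drift in \eqref{appro} is $-\frac12\nabla U_\delta(u)$, where
\[
U_\delta(y):=2c_0\,\delta^{-2}\int_{F_\delta(y)/\delta}^\infty\psi(r)\,dr.
\]
It is classical \cite{dpz} that the probability measure $\nu_\delta$ proportional to
\[
\exp\Big(-\int_0^1U_\delta(x(\theta))\,d\theta\Big)\,\mu(dx)
\]
is reversible for \eqref{appro}. The function $U_\delta$ is non-negative, vanishes on $\overline O$, and tends to $+\infty$ outside. Hence $\nu_\delta\to\nu$ in total variation, and $c\nu\le\nu_\delta\le C\mu$.

Let $u^\delta$ be stationary and $q\ge2$. Since $\nu_\delta\le C\mu$,
\[
\|u^\delta(t,\theta)-u^\delta(t,\theta')\|_q\le C_q|\theta-\theta'|^{1/2}.
\]
By the Lyons--Zheng decomposition \cite[Theorem 5.7.1]{fot}, $\langle u^\delta_t-u^\delta_s,h\rangle$ is half the difference of the increments of a forward and a backward martingale, both with bracket $|t-s|\,\|h\|_{L^2}^2$. Its $L^q$ norm is thus at most $C_q|t-s|^{1/2}\|h\|_{L^2}$. Averaging over an interval of length $|t-s|^{1/2}$ which contains $\theta$, we get
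\[
\|u^\delta(t,\theta)-u^\delta(s,\theta)\|_q\le C_q|t-s|^{1/4},\qquad|t-s|\le1.
\]
By Kolmogorov's criterion, $\E\sup_{s\le t}[u^\delta_s]_\alpha$ is bounded uniformly in $\delta$. Since $c\nu\le\nu_\delta$, this remains true for the initial law $\nu$. By Theorem \ref{main}(3) and Fatou's lemma, $[u_s]_\alpha$ is then a.s. bounded on $[0,t\wedge\zeta[$. So $\zeta=\infty$ a.s. for $\nu$-almost every $x$. Reversibility of $\nu$ follows from that of $\nu_\delta$ by letting $\delta\to0$.

It remains to pass from almost every $x$ to every $x$. For a Borel function $f:\cX_\alpha\to[0,1]$, put $Q_tf(x):=\E[f(u_t)\un_{\{t<\zeta\}}]$. By pathwise uniqueness, $(Q_t)$ is a semigroup. Take $M$ so large that $T=T(M)\le t$, and let $x,x'\in\cA_0(M)$ be close. On $\{[w]_{0,T}\le2M\}$ both lifetimes exceed $T$, by Proposition \ref{apriori}. We let $\delta\to0$ in \eqref{lip2}. The resulting bound extends to Borel functions, because smooth cylindrical functions determine the total variation norm. We apply it to $Q_{t-T}f$ and use \eqref{fernique}:
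\begin{equation}\label{feller}
|Q_tf(x)-Q_tf(x')|\le C\,T(M)^{-1/2}\|x-x'\|_\infty+Ce^{-cM^2}.
\end{equation}

Fix $x\in\cA_0(M_0)$. Take a piecewise linear interpolation of $x$, and push it slightly along $g_{\delta_0}$ near $\partial O$. This shows that $x$ is a uniform limit of Lipschitz paths from $a$ to $b$ in $O$, with $\alpha$-H\"older seminorms at most $CM_0$. Every $C^\alpha$ neighbourhood of such a path has positive $\mu$-measure. So for large $M$, every uniform neighbourhood of $x$ in $\cA_0(M)$ has positive $\nu$-measure.

Suppose that $Q_tf$ is $\nu$-a.e. equal to a constant. Letting $x'\to x$ and then $M\to\infty$ in \eqref{feller}, we see that $Q_tf(x)$ equals this constant. For $f=1$ this gives $\zeta=\infty$ a.s. For the indicator of a $\nu$-null set it gives absolute continuity.

\subsection{Convex domains}
For $y\in\partial O$, the affine function $\ell_y(y'):=n(y)\cdot(y'-y)$ is non-negative on $\overline O$. If it vanishes at $y'\in\partial O$, then $n(y')=n(y)$. By compactness there are $c_2,\rho>0$ such that
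\[
n(y)\cdot g(y')\ge c_2\qquad\text{whenever }y,y'\in\partial O\text{ and }\ell_y(y')\le\rho.
\]

Fix $s<t<\zeta$. Let $K^*$ and $w^*$ be the maxima of $K_{s,\cdot}$ and $|w_{s,\cdot}|$ on $[s,t]\times[0,1]$. If $K^*>0$, it is attained at a point $(r,\theta)$ of the support of $\eta$. Put $y=u(r,\theta)$. The function $H_q:=P_{q-s}\ell_y(u_s)$ is caloric and non-negative, and by \eqref{mild}
\[
|\ell_y(u)-H|\le\varepsilon:=C(w^*+K^*).
\]
Suppose that $\varepsilon\le\rho/2$. Let $K'$ be the part of $K_{s,\cdot}$ which comes from the closed set $\{\ell_y(u)\ge\rho\}$. On that set $H\ge\rho/2$, so the maximum principle gives $K'\le2K^*H/\rho$ everywhere. Since $H(r,\theta)\le\varepsilon$, we have $K'(r,\theta)\le C\varepsilon K^*$. By \eqref{mild} again,
\[
0=\ell_y(u(r,\theta))\ge-w^*+c_2K^*-CK'(r,\theta)\ge-w^*+(c_2-C\varepsilon)K^*.
\]
Thus $K^*\le2w^*/c_2$ whenever $w^*+K^*$ is below a fixed constant. Both quantities are continuous in $t$ and vanish at $t=s$. So the inequality holds as soon as $w^*$ alone is below a fixed constant.

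It follows that, for each $t_1$, we have $\|K_{s,t}\|_\infty\le C[w]_{0,t_1}(t-s)^{\alpha/2}$ for $s<t<\zeta\wedge t_1$, provided that $t-s$ is smaller than a positive number which depends only on $[w]_{0,t_1}$. By Lemma \ref{holder}, applied on finitely many intervals, $[u_t]_\alpha$ is bounded on $[0,\zeta\wedge t_1[$. Hence $\zeta=\infty$, and Theorem \ref{main2} is proved. \qed

\end{document}
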